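\documentclass{amsart}

\usepackage{amsmath,amssymb,enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\numberwithin{equation}{section}
\allowdisplaybreaks

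\begin{document}

\title[Ballistic fluctuations for KdV]{Ballistic fluctuations for KdV with white noise spatial asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-scale spacetime fluctuations of the Korteweg--de Vries equation on the line with white noise initial data. When space and time are dilated by the same factor, the solution converges to a Gaussian field whose covariance is given explicitly by Airy functions.

The convergence holds jointly for the conserved densities built from the diagonal Green's function. In the limit these are all linear functionals of one white noise in position and energy, which streams with an explicit velocity. This proves the prediction of generalized hydrodynamics for KdV in thermal equilibrium. As an application, we find the long-time mean profile of a localized perturbation of any size.

The proof rests on an exact quadratic identity for the Green's function. It does not use Anderson localization.
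\end{abstract}

\maketitle

\section{Introduction}

The Korteweg--de Vries (KdV) equation
\begin{equation}\label{eq:kdv}
\frac{d}{dt} q = -q''' + 6qq'
\end{equation}
is the basic model for long waves in a shallow channel. For decaying and for periodic waves, its Cauchy problem is understood down to the sharp regularity $H^{-1}$~\cite{KT,KV}.

Many waves of interest neither decay nor repeat. Laurens~\cite{Laurens} proved global well-posedness for $H^{-1}(\R)$ perturbations of a class of regular backgrounds with no prescribed spatial asymptotics. Bounded solutions are unique~\cite{CKV}, and smooth bounded data admit global solutions~\cite{Kotani,Zhang}. One motivation given in~\cite{Laurens} is the question that follows existence: what becomes of a localized disturbance of such a background? For periodic and finite-gap backgrounds, see~\cite{MLT,BdR}.

Our objective is to answer this question for the most disordered background, Gaussian white noise, which is normalized here by $\E\, q(x)q(x')=\delta(x-x')$. This is the Gibbs state for the conserved quantity $\int q^2$, and so it describes KdV in thermal equilibrium. It is invariant under~\eqref{eq:kdv} on the circle~\cite{QV} and on the line~\cite{KMV}, and mixing of the flow on the line is the subject of the recent preprint~\cite{Mixing}. We will find the scale on which correlations spread and their exact limiting shape.

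White noise cannot be squared, so we first specify what a solution is. For $z$ in the upper half-plane $\C_+$, let $g(x;z,q)$ denote the diagonal Green's function of $-\partial^2+q-z$, and write $p=1/(2g)$.

\begin{dfn}\label{dfn:sol}
A jointly measurable process $q:\R\times\Omega\to H^{-1}_\loc(\R)$ is a \emph{white noise solution} of KdV if it satisfies the following:
\begin{enumerate}[label=(\roman*)]
\item $q(t)$ is white noise for every $t\in\R$,
\item For every $t\in\R$ and every $z$ in some nonempty open subset of $\C_+$, almost surely
\begin{equation}\label{eq:green}
p(t)-p(0)=\int_0^t \big[(2q+4z)p\big]'(s)\,ds \quad\text{as distributions in }x.
\end{equation}
\end{enumerate}
\end{dfn}

The microscopic conservation law~\eqref{eq:green} is from~\cite{KV}. Killip, Murphy, and Vi\c{s}an constructed a white noise solution by the method of commuting flows, and used this law to give meaning to~\eqref{eq:kdv}; see~\cite[\S7]{KMV}. Our arguments use only Definition~\ref{dfn:sol}, so they require neither a particular construction nor uniqueness. They also apply to the flow on large circles (cf.\ Section~\ref{sec:circle}). Other noise strengths are obtained by scaling.

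For $\lambda\in\R$ we define
\begin{equation}\label{eq:N}
\frac1{N(\lambda)} = 2^{1/3}\pi^2\,(\Ai^2+\Bi^2)(-2^{2/3}\lambda)
=\sqrt{2\pi}\int_0^\infty e^{-2\lambda u-u^3/6}\,\frac{du}{\sqrt u}
\end{equation}
(see~\cite[\S9.11]{DLMF} for the second equality), and
\begin{equation}\label{eq:v}
\rho=N',\qquad \gamma=\frac{\rho}{4N},\qquad v(\lambda)=-4\lambda-\frac1{\gamma(\lambda)} .
\end{equation}
The functions $\rho$ and $\gamma$ are the density of states and the Lyapunov exponent of $-\partial^2+q$~\cite{FL,Halperin}. By~\eqref{eq:N}, $1/N$ is decreasing and log-convex. Therefore $\gamma>0$, $\gamma'\leq0$, and $v'\leq-4$, and so $v$ is a diffeomorphism of $\R$. We define the profile $P$ by
\begin{equation}\label{eq:P}
P(v(\lambda))=\frac{16\gamma(\lambda)^2\rho(\lambda)}{|v'(\lambda)|} .
\end{equation}

\begin{thm}[Ballistic fluctuations]\label{thm:main}
Let $q$ be a white noise solution of KdV. As $\eps\to0$, the random variables
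\begin{equation*}
Q_\eps(T,f)=\sqrt\eps\int f(\eps x)\,q(T/\eps,x)\,dx,\qquad T\in\R,\ f\in C_c^\infty(\R),
\end{equation*}
converge, in finite-dimensional distributions and in covariance, to the centered Gaussian field with
\begin{equation*}
\E\big[Q(T,f)Q(T',h)\big]=\iint f\big(X+(T-T')\xi\big)\,h(X)\,P(\xi)\,d\xi\,dX .
\end{equation*}
\end{thm}

In other words, the two-point function behaves in the weak sense like
\begin{equation*}
\E\big[q(t,x)q(0,0)\big]\approx \tfrac1t P\big(\tfrac xt\big)\quad\text{as }t\to\infty .
\end{equation*}
The spreading is a nonlinear effect: the Airy equation also preserves white noise, but there the limiting profile on this scale is a point mass at $\xi=0$. The function $P$ is a smooth positive probability density. Laplace's method shows that $\log P(\xi)\sim-\frac13\xi^{3/2}$ as $\xi\to+\infty$, which is the direction of solitons, and $P(\xi)\sim\frac{3\sqrt3}{\pi}|\xi|^{-5/2}$ as $\xi\to-\infty$, which is the direction of radiation.

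Theorem~\ref{thm:main} is one case of a description of the conserved densities together. Let $\mathcal W$ be a Gaussian white noise on the plane $(X,\lambda)$ with intensity $\rho(\lambda)\,dX\,d\lambda$.

\begin{thm}[Free streaming]\label{thm:stream}
Let $q$ be a white noise solution of KdV, and let $A$ range over $q$ and the real and imaginary parts of $p(z)$, $z\in\C_+$. There are functions $A^\dr\in L^2(\rho\,d\lambda)$, with $q^\dr=-4\gamma$, such that as $\eps\to0$
\begin{equation*}
\sqrt\eps\int f(\eps x)\big[A(T/\eps,x)-\E A\big]dx
\ \longrightarrow\
\iint f\big(X+v(\lambda)T\big)A^\dr(\lambda)\,\mathcal W(dX,d\lambda)
\end{equation*}
in finite-dimensional distributions and in covariance, jointly in $A$, $T\in\R$, and $f\in C_c^\infty(\R)$.
\end{thm}

The \emph{dressed} functions $A^\dr$ are determined by a linear boundary value problem in $\C_+$ (cf.\ Section~\ref{sec:conv}). The proof shows that no randomness is created on this scale: the field at time $T$ is close in $L^2(\Omega)$ to a fluctuation field of the initial data.

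We now return to localized disturbances. Suppose that $q(t)=\mathcal S_t(q(0))$ for measurable maps $\mathcal S_t$ that commute with translations, as is the case for a limit of translation-invariant flows. For $h\in L^2(\R)$, the Cameron--Martin theorem shows that $q^h(t)=\mathcal S_t(q(0)+h)$ is defined almost surely.

\begin{cor}[Localized perturbations]\label{cor:local}
Given a compactly supported $h\in L^2(\R)$ of any size, there is $P_h\in L^1(\R)$ with $\int P_h=\int h$ so that
\begin{equation*}
\lim_{t\to\infty}\E\int\varphi(x/t)\,q^h(t,x)\,dx=\int\varphi(\xi)P_h(\xi)\,d\xi
\quad\text{for all }\varphi\in C_c^\infty(\R).
\end{equation*}
\end{cor}

The profile $P_h$ is given by~\eqref{eq:Ph} below.

The form of Theorem~\ref{thm:stream} is predicted by generalized hydrodynamics~\cite{CDY,BCDF,Spohn}. The general formula for correlations is due to Doyon and Spohn~\cite{DS}. For KdV the theory has been developed mainly for soliton gases~\cite{El,BDE,Doyon26}. Doyon~\cite{Doyon22} proved linearized Euler equations for spin chains on an abstract space of conserved quantities. To reach an explicit answer one must show, in addition, that the currents have no component along conserved quantities other than the known ones. This is the main difficulty here.

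Rigorous fluctuation theorems of this type were first obtained for hard rods~\cite{Spohn82,BW}. The closest earlier work concerns the Toda lattice in thermal equilibrium. There Aggarwal~\cite{Aggarwal} established the effective velocities of quasiparticles, and Aggarwal and Nicoletti~\cite{AN1} obtained Gaussian fluctuations and the scaling of two-point functions; see also~\cite{AN2} for the hydrodynamic limit. Their approach follows the localization centers of the eigenvectors of the Lax matrix. We do not know of an earlier result of this kind for a nonlinear dispersive PDE in thermal equilibrium, and we have not found~\eqref{eq:P} in the literature.

Our results concern conserved densities, tested against macroscopic functions. We do not obtain pointwise asymptotics of the two-point function or diffusive corrections.

We now outline the argument. As for stochastic particle systems~\cite{BR}, the task is a Boltzmann--Gibbs principle: after averaging in time, each current should equal a linear combination of conserved densities. On the real axis, $\Re p$ is a density for the Lyapunov exponent and $\Im\partial_zp$ is a density for the number of states. Generalized hydrodynamics asserts that these two quantities travel at the same speed, which is to say that the $2\times2$ determinant formed by the two densities and their currents vanishes. We compute this determinant exactly at $z=\lambda+iy$. It is the sum of a constant, a space derivative, a time derivative, and the error
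\begin{equation*}
2y\,\partial_\lambda\Re(r_+\overline{r_-}),
\end{equation*}
where $r_\pm$ are the logarithmic derivatives of the Weyl solutions. This identity is the main new ingredient. The error is small enough that the elementary bound $O(1/y)$ on its correlation length suffices to discard it as $y\to0$.

It remains to linearize the determinant. For this we adapt Zamolodchikov's observation~\cite{Zam} that such determinants are insensitive to separating their two factors, up to total derivatives; see also~\cite{Cardy}. Every estimate in the paper is then made at a single time.

This paper is organized as follows. Section~\ref{sec:green} contains the fixed-time estimates and computes the averages of the densities and currents. In Section~\ref{sec:identity} we prove the quadratic identity and linearize it. In Section~\ref{sec:modes} we construct the normal modes and show that they are transported. In Section~\ref{sec:conv} we find their covariance, show that they span the conserved densities, and conclude Theorems~\ref{thm:main} and~\ref{thm:stream}. Sections~\ref{sec:local} and~\ref{sec:circle} treat localized perturbations and large circles.

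\section{Diagonal Green's function}\label{sec:green}

In this section $q$ is white noise at one fixed time. We write $z=\lambda+iy$ with $y>0$, and $\kappa=\sqrt{-z}$ with $\Re\kappa>0$. Primes denote $x$-derivatives, except on functions of the spectral variable alone, and a subscript $z$ denotes $\partial_z$. The norm in $L^k(\Omega)$ is $\norm{\cdot}_k$.

\subsection{Observables}
Given a measurable function $A=A(q)$, we write $A(x)=A(q(\cdot+x))$. Let $q^{(n)}$ agree with $q$ on $[-n,n]$ and be resampled independently elsewhere, and set $\delta_nA=A(q)-A(q^{(n)})$. We denote by $\cA$ the Fr\'echet algebra of those $A$ for which all of the seminorms
\begin{equation*}
\norm A_k+\sup_{n\geq1}n^m\norm{\delta_nA}_k,\qquad k,m<\infty,
\end{equation*}
are finite. The conditional expectation of $A$ given $q|_{[-n,n]}$ is within $\norm{\delta_nA}_k$ of $A$ in $L^k$, and so
\begin{equation}\label{eq:cov}
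|\Cov(A(x),B(0))|\leq\norm A_2\norm{\delta_nB}_2+\norm B_2\norm{\delta_nA}_2\quad\text{for }|x|\geq2n .
\end{equation}

Let $\cA'$ be the space of random distributions $A=A_0+A_1'+\dots+A_m^{(m)}$ with $A_0,\dots,A_m\in\cA$. It contains $q$, for which we may take $A_0=\int_0^1q$. For $A,B\in\cA'$ we set $\E A=\E A_0$ and
\begin{equation*}
\ip AB=\int\Cov(A_0(x),B_0(0))\,dx,\qquad
Y_\eps(A;f)=\sqrt\eps\int f(\epsilon x)[A(x)-\E A]\,dx .
\end{equation*}
The form $\ip\cdot\cdot$ is taken to be bilinear, and $\norm A_\cH^2=\ip A{\bar A}$. By part (i) of the next lemma it is well defined and nonnegative. Dividing the real elements of $\cA'$ by the null vectors and completing, we obtain a Hilbert space $\cH$. Constants and $x$-derivatives vanish in $\cH$.

\begin{lem}\label{lem:static}
\begin{enumerate}[label=(\roman*)]
\item For $A,B\in\cA'$ and $f,h\in C_c^\infty(\R)$ we have
\begin{equation*}
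\E[Y_\eps(A;f)Y_\eps(B;h)]\to\ip AB\int fh\,dX\quad\text{as }\eps\to0 .
\end{equation*}
Any finite family of these variables converges in law to a centered Gaussian vector. If $A\in\cA$, then $\norm{Y_\eps(A;f)}_2\leq C\norm f_{L^2}$, where $C$ is a continuous seminorm of $A$.
\item If $A\in\cA$ obeys $\norm A_2\leq\alpha$ and $\norm{\delta_nA}_2\leq Me^{-cn}$ with $0<c\leq1$, then
\begin{equation*}
\norm A_\cH^2\lesssim c^{-1}\alpha^2\log(2+M/\alpha).
\end{equation*}
\item If $A,B\in\cA$ have mean zero and $\chi\in C_c^\infty(\R)$ is a probability density with $\chi\leq1$, then $\norm{A\,(\chi*B)}_\cH^2\lesssim_{A,B}\norm\chi_{L^\infty}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $A,B\in\cA$ the covariance in (i) equals
\begin{equation*}
\int\Cov(A(x),B(0))\int f(X+\eps x)h(X)\,dX\,dx ,
\end{equation*}
and the first factor decays rapidly by~\eqref{eq:cov}. This gives the limit and the bound. Each $x$-derivative on $A$ or $B$ contributes a factor of $\eps$. Replacing the observables by their conditional expectations given $q|_{[-n,n]}$ makes an error in $\cH$ that vanishes as $n\to\infty$. After this replacement, the central limit theorem for finitely dependent variables applies.

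For (ii), we bound the covariance by the smaller of $\alpha^2$ and~\eqref{eq:cov}.

For (iii), we may assume that $A$ and $B$ are real. Then
\begin{equation*}
\norm{A\,(\chi*B)}_\cH^2=\iiint\chi(s)\chi(s')\Cov\big(A(x)B(x-s),A(0)B(-s')\big)\,dx\,ds\,ds' .
\end{equation*}
The covariance is a fourth cumulant plus two products of two-point covariances. Each product contributes $O(\norm\chi_{L^\infty})$. The cumulant decays rapidly in the diameter of the four points, as one sees by taking conditional expectations and splitting the points at their largest gap. It is therefore integrable, and contributes $O(\norm\chi^2_{L^\infty})$.
\end{proof}

\subsection{Weyl solutions}
Let $\psi_\pm$ be the solutions of $-\psi''+q\psi=z\psi$ that are square-integrable at $\pm\infty$, normalized by $\psi_\pm(0)=1$, and let $r_\pm=\psi_\pm'/\psi_\pm$. As $b(x)=\int_0^xq$ is continuous, every solution is $C^1$. The following is a quantitative form of Weyl's classical argument.

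\begin{lem}\label{lem:weyl}
Fix $R\geq1$. Almost surely $\psi_\pm$ exist and are unique. There is a random variable $K\geq2$ with all moments finite so that for $|z|\leq R$ we have
\begin{equation}\label{eq:rbound}
\pm\Im r_\pm(x)\geq\tfrac yK\big(1+|r_\pm(x)|^2\big)\quad\text{for }x\in[0,1].
\end{equation}
Moreover, for each $k<\infty$ there is $c>0$ so that for $|z|\leq R$ and $\pm x\geq0$,
\begin{equation}\label{eq:decay}
\norm{\psi_\pm(x)}_k+\norm{\psi'_\pm(x)}_k\lesssim y^{-1}e^{-cy|x|},\qquad
\norm{\delta_nr_\pm}_k\lesssim y^{-2}e^{-cyn}.
\end{equation}
These bounds hold uniformly for the potentials $\eta q+V$ with $0\leq\eta\leq1$ and deterministic real $|V|\leq1$.
\end{lem}

\begin{proof}
The parameters $\eta$ and $V$ do not affect the estimates, so we omit them. On $[n,n+1]$, let $b_n=b-b(n)$ and $\Lambda_n=2+\sup|b_n|$. For any solution $\psi$, the vector $(\Lambda_n\psi,\psi'-b_n\psi)$ solves a linear system with coefficients of size $O(\Lambda_n)$. We apply Gr\"onwall's inequality, and compare $\psi$ with a linear function on an interval of length $c/\Lambda_n$. With $e=|\psi|^2+|\psi'|^2$ and $K_n=e^{C\Lambda_n}$, this gives
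\begin{equation}\label{eq:cell}
\sup_{[n,n+1]}e\leq K_n\inf_{[n,n+1]}e
\qquad\text{and}\qquad
\sup_{[n,n+1]}e\leq K_n\int_n^{n+1}|\psi|^2\,dx .
\end{equation}
The $K_n$ are independent and identically distributed, with all moments finite.

If two independent solutions were square-integrable at $+\infty$, then~\eqref{eq:cell} and the constancy of their Wronskian would give $\sum_{n\geq0}K_n^{-1}<\infty$, which almost surely fails. So we are in the limit point case, and
\begin{equation*}
\Im(\psi_+'\overline{\psi_+})(x)=y\int_x^\infty|\psi_+|^2 .
\end{equation*}
Together with~\eqref{eq:cell} and the same argument at $-\infty$, this gives~\eqref{eq:rbound} with $K=K_{-1}K_0K_1$.

Next, let $I_n=\int_n^\infty|\psi_+|^2$. The same identity yields $I_0\leq Ky^{-2}$ and $yI_n\leq K_n(I_n-I_{n+1})$. Therefore on $[n,n+1]$ we have
\begin{equation*}
|\psi_+|^2+|\psi_+'|^2\leq K_nI_n\leq K_nKy^{-2}\prod_{l=0}^{n-1}\big(1-y/K_l\big).
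\end{equation*}
Independence and H\"older's inequality give the first part of~\eqref{eq:decay}. Finally, $\delta_nr_+$ is the Wronskian of the Weyl solutions for $q$ and $q^{(n)}$. This is constant on $[0,n]$, and evaluating it at $n$ gives the second part. The case of $\psi_-$ follows by reflection.
\end{proof}

We call a family $A(z)\in\cA$ \emph{tame} if for each $k$ and $R$ there are $C,c>0$ such that
\begin{equation*}
\norm A_k\leq Cy^{-C}\quad\text{and}\quad\norm{\delta_nA}_k\leq Cy^{-C}e^{-cyn}\quad\text{for }|z|\leq R .
\end{equation*}
Tame families form an algebra. The $z$-derivative of a holomorphic tame family is tame by Cauchy's estimates. By Lemma~\ref{lem:weyl}, the families $r_\pm$,
\begin{equation*}
p=\frac1{2g}=\frac{r_--r_+}2,\qquad a=\frac{r_-+r_+}2,
\end{equation*}
as well as $1/p$ and $\log p$, are tame. Here we used that $\Im p\leq-y/K$.

The Riccati equation $r_\pm'+r_\pm^2=q-z$ is equivalent to
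\begin{equation}\label{eq:riccati}
p'=-2ap,\qquad q=a'+a^2+p^2+z .
\end{equation}
Taking imaginary parts or $z$-derivatives removes $q$ from the Riccati equation. Hence $p$, $p_z$, $\Im a$, and $a_z$ are all $C^1$ in $x$, with tame derivatives. Whenever $A$ and $A'$ are in $\cA$, we have
\begin{equation*}
qA=(aA)'-aA'+(a^2+p^2+z)A\in\cA' .
\end{equation*}
In particular, the current in~\eqref{eq:green} is
\begin{equation}\label{eq:j}
j:=-(2q+4z)p=j^\circ+p'',\qquad\text{where}\quad j^\circ=r_+^3-r_-^3-6zp\ \text{ is tame}.
\end{equation}

\subsection{Averages}
The formula for $w$ in the next proposition goes back to~\cite{FL,Halperin}. We include the proof because it also yields the mean current.

\begin{prop}\label{prop:mean}
The function $w(z)=\E p$ is holomorphic near $\overline{\C_+}$, and
\begin{equation}\label{eq:mean}
J(z):=\E j=-1-4zw(z),\qquad \ip q{p(z)}=-w'(z).
\end{equation}
On the real axis we have
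\begin{equation}\label{eq:axis}
\Re w=\gamma,\qquad\Im w'=-\pi\rho,\qquad\Re J=v\gamma,\qquad\Im J'=-\pi v\rho .
\end{equation}
As $R\to\infty$, $R^{-1/2}w(Rz)\to\kappa$ in $C^1$ on compact subsets of $\overline{\C_+}\setminus\{0\}$.
\end{prop}

\begin{proof}
The process $r=r_-(x)$ is stationary, is adapted to the increments of $b$ to the left of $x$, and solves $dr=-(z+r^2)\,dx+db$. As $\Im r<0$, the function $f(s)=\E e^{-isr}$ is bounded and smooth on $[0,\infty)$. It\^o's formula and stationarity give
\begin{equation*}
f''(s)=\big(z+\tfrac i2s\big)f(s).
\end{equation*}
The bounded solutions are the multiples of $\mathsf A(z+\frac i2s)$, where $\mathsf A(z)=\Ai(2^{2/3}e^{-i\pi/3}z)$ has no zeros in $\overline{\C_+}$. Computing $f'(0)$ and $f'''(0)$, we find
\begin{equation*}
\E r=-\frac{\mathsf A'(z)}{2\mathsf A(z)},\qquad\E r^3=\tfrac12-z\,\E r .
\end{equation*}
By reflection, $-r_+$ has the same law as $r_-$. So $w=\E r$, and~\eqref{eq:j} gives the formula for $J$. The convergence to $\kappa$ follows from the asymptotics of the Airy function.

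For real $\lambda$ we have $\mathsf A(\lambda)=\frac12e^{i\pi/3}(\Ai-i\Bi)(-2^{2/3}\lambda)$ by~\cite[\S9.2]{DLMF}. The Wronskian of $\Ai$ and $\Bi$ is $1/\pi$, so $\Im w=-\pi N$. Also, $\Re w=-\frac14(\log|\mathsf A|^2)'=\gamma$. Now~\eqref{eq:axis} follows from~\eqref{eq:v} and the formula for $J$.

Lastly, the Wronskian identity gives
\begin{equation*}
r_-(q+c1_{[-n,n]})-r_-(q)=c\int_{-n}^0\psi_-\tilde\psi_-\,dx,
\qquad \partial_zr_-=-\int_{-\infty}^0\psi_-^2\,dx,
\end{equation*}
where $\tilde\psi_-$ belongs to the shifted potential. By the Cameron--Martin formula and Lemma~\ref{lem:weyl}, it follows that $\E[r_-\int_{-n}^nq]=\E\int_{-n}^0\psi_-^2$. Letting $n\to\infty$ we obtain $\ip q{r_-}=-\E\,\partial_zr_-$. The same holds for $r_+$, which completes~\eqref{eq:mean}.
\end{proof}

\subsection{Two estimates}
The first estimate recovers $q$ from $p$ at high energy.

\begin{lem}\label{lem:high}
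There is $C>0$ so that for $z\in\C_+$ with $|z|\geq1$ we have
\begin{equation*}
\norm{2\kappa p(z)-q}_\cH\lesssim|z|^{-3/8}\big(|z|/y\big)^C .
\end{equation*}
\end{lem}

\begin{proof}
Let $R=|z|$. The potential $R^{-1}q(R^{-1/2}x)$ has the law of $\eta q$ with $\eta=R^{-3/4}$, and this rescaling divides the norm in question by $R^{3/4}=\eta^{-1}$. So it suffices to show that for the potential $\eta q$ and $|z|=1$ we have
\begin{equation}\label{eq:smallnoise}
\norm{2\kappa p-\eta q}_\cH\lesssim\eta^{3/2}y^{-C}.
\end{equation}
The functions $e_\pm=r_\pm\pm\kappa$ solve $e_\pm'=\eta q\pm2\kappa e_\pm-e_\pm^2$. Therefore
\begin{equation*}
2\kappa p-\eta q=-\tfrac12(e_+^2+e_-^2)\quad\text{in }\cH .
\end{equation*}
Integrating the derivative of the Wronskian of $\psi_+$ and $e^{-\kappa x}$ gives
\begin{equation*}
e_+(0)=\eta\int_0^\infty b(x)\big(\psi_+e^{-\kappa x}\big)'\,dx .
\end{equation*}
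So $\norm{e_+}_4\lesssim\eta y^{-C}$ by~\eqref{eq:decay}, and likewise for $e_-$. Applying Lemma~\ref{lem:static}(ii) to the tame families $e_\pm^2$ yields~\eqref{eq:smallnoise}.
\end{proof}

The second estimate controls the error in our quadratic identity.

\begin{lem}\label{lem:error}
Given $\phi\in C_c^\infty(\R)$, the observable
\begin{equation*}
E_y=y\int\phi(\lambda)\,(r_+\overline{r_-})(\lambda+iy)\,d\lambda
\end{equation*}
obeys $\norm{E_y}_\cH^2\lesssim y\log^5(2/y)$ for $0<y\leq1$.
\end{lem}

\begin{proof}
Let $I$ be a compact interval containing the support of $\phi$. We claim that
\begin{equation}\label{eq:rr}
\int_I\int_0^1|r_+r_-|\,dx\,d\lambda\lesssim K^C\log^2(2/y).
\end{equation}
Granting this, the observable $\int_0^1E_y(x)\,dx$, which equals $E_y$ in $\cH$, has $L^2(\Omega)$ norm $\lesssim y\log^2(2/y)$. It also obeys the tame bound on $\delta_n$. The result then follows from Lemma~\ref{lem:static}(ii).

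To prove~\eqref{eq:rr}, we first show that uniformly for $\lambda\in I$,
\begin{equation}\label{eq:rint}
\int_0^1|r_\pm|\,dx\lesssim K^C\log(2/y).
\end{equation}
The function $s=1/(r_\pm-b)$ solves $s'=(1+bs)^2+zs^2$. So there is $c>0$ such that $|s'-1|\leq\frac12$ wherever $|s|\leq c/\Lambda_0$. Consider a subinterval of $[0,1]$ of length $c/(4\Lambda_0)$. If $|s|\leq c/(2\Lambda_0)$ at one of its points, then $\Re s'\geq\frac12$ at all of them. Consequently
\begin{equation*}
\big|\{x\in[0,1]:|s(x)|\leq\tau\}\big|\lesssim\Lambda_0\tau\quad\text{for all }\tau>0 .
\end{equation*}
As $|r_\pm|\leq K/y$ by~\eqref{eq:rbound}, this proves~\eqref{eq:rint}.

Next, the Wronskian of $\psi_+$ and $\psi_-$ is $1/g(0)$, and so
\begin{equation*}
(r_+r_-)(x)=(r_--r_+)(x)\,\psi_+'(x)\psi_-'(x)\,g(0).
\end{equation*}
We use~\eqref{eq:cell} together with the identity $(1+|r_+|^2)(1+|r_-|^2)=|1+r_+\overline{r_-}|^2+|r_+-r_-|^2$ at $x=0$. For $x\in[0,1]$ this gives
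\begin{equation*}
|\psi_+'(x)\psi_-'(x)\,g(0)|\leq K\big(1+|g(0)|+|\tilde g(0)|\big),
\qquad \tilde g:=r_+r_-g=\big(r_+^{-1}-r_-^{-1}\big)^{-1}.
\end{equation*}
Both $g(0)$ and $\tilde g(0)$ map $\C_+$ to itself, and both are at most $K^C$ in modulus at $z=i$. By the Herglotz representation, any such function $H$ obeys
\begin{equation*}
\int_I|H(\lambda+iy)|\,d\lambda\lesssim|H(i)|\log(2/y).
\end{equation*}
Together with~\eqref{eq:rint}, this proves~\eqref{eq:rr}.
\end{proof}

\section{A quadratic identity}\label{sec:identity}

From now on $q$ is a white noise solution. We evaluate observables at $q(t)$, and write $Y_\eps(A;T,f)$ for $Y_\eps(A;f)$ at time $t=T/\eps$. The estimates of Section~\ref{sec:green} hold at every time with the same constants.

After pairing with a test function, both sides of~\eqref{eq:green} are holomorphic functions of $z\in\C_+$ with values in $L^2(\Omega)$. Therefore
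\begin{equation}\label{eq:cons}
\partial_tp+j'=0\quad\text{and}\quad\partial_tp_z+j_z'=0\quad\text{for all }z\in\C_+ .
\end{equation}
Such equations are always meant in integrated form, for functions of $t$ with values in $L^k(\Omega;H^{-2}_\loc)$, $k<\infty$. The product rule holds for two factors $A\in H^1_\loc$ and $B\in H^2_\loc$ with $\partial_tA\in H^{-2}_\loc$ and $\partial_tB\in H^{-1}_\loc$, when these norms have bounded moments. Indeed, we may mollify in $x$ and pass to the limit, since multiplication is continuous on $H^2_\loc\times H^{-2}_\loc$ and on $H^1_\loc\times H^{-1}_\loc$.

\begin{dfn}
We call $A\in\cA'$ \emph{negligible} if for all $f\in C_c^\infty(\R)$ and $T_1<T_2$,
\begin{equation*}
\int_{T_1}^{T_2}Y_\eps(A;T,f)\,dT\to0\quad\text{in }L^2(\Omega)\text{ as }\eps\to0 .
\end{equation*}
We write $A\sim B$ if $A-B$ is negligible.
\end{dfn}

By Lemma~\ref{lem:static}(i), the upper limit of the $L^2(\Omega)$ norm of this integral is at most $(T_2-T_1)\norm f_{L^2}\norm A_\cH$. So the negligible observables form a subspace of $\cA'$ that is closed under $\norm\cdot_\cH$. It contains constants and $x$-derivatives.

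It also contains time derivatives. Suppose that $A,B\in\cA'$ and $\partial_tA=B$. Then $\E B=0$, because the law of $q(t)$ is constant. The integral for $B$ therefore equals $\eps[Y_\eps(A;T_2,f)-Y_\eps(A;T_1,f)]$, which tends to zero.

We will use the evolution of two more functions,
\begin{equation*}
\theta=-\tfrac12\Im\log p\qquad\text{and}\qquad\beta=-\tfrac12\Re\frac{p_z}p .
\end{equation*}
By~\eqref{eq:riccati} they satisfy $\theta'=\Im a$ and $\beta'=\Re a_z$, and so they are $C^2$ in $x$. The function $p$ is too rough for the usual chain rule. We use instead a commutator argument in the spirit of DiPerna and Lions~\cite{DL}.

\begin{lem}\label{lem:chain}
For each $z\in\C_+$ we have
\begin{equation*}
\partial_t\theta=2q\theta'+4\Im(za),\qquad
\partial_t\beta=2q\beta'+4\Re(za_z+a).
\end{equation*}
\end{lem}

\begin{proof}
Let $\tilde p$ be either $\bar p$ or $p_z$. By~\eqref{eq:cons},
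\begin{equation*}
\partial_tp=(2qp+f)'\quad\text{and}\quad\partial_t\tilde p=(2q\tilde p+\tilde f)',
\end{equation*}
where $f=4zp$, and $\tilde f$ is $4\bar z\bar p$ or $4zp_z+4p$ respectively. The ratio $U=\tilde p/p$ lies in $H^2_\loc$: in the first case $U=e^{4i\theta}$, and in the second $U'=-2a_z$. We claim that
\begin{equation}\label{eq:U}
\partial_tU=2qU'+\frac{\tilde f'-Uf'}p .
\end{equation}

Fix an even probability density $\varphi\in C_c^\infty(\R)$, and write $\tau_hA=A(\cdot-h)$ and $A_\delta=\int\varphi(s)\tau_{\delta s}A\,ds$. By~\eqref{eq:rbound}, $1/p_\delta$ has moments bounded uniformly in $t$ and $\delta\leq1$. So the quotient rule applies to $U^\delta=\tilde p_\delta/p_\delta$. With $m=2qp\in H^{-1}_\loc$, it gives
\begin{equation*}
p_\delta\,\partial_tU^\delta=\int\varphi'(s)\,\frac{\tau_{\delta s}U-U^\delta}\delta\,\tau_{\delta s}m\,ds+\tilde f_\delta'-U^\delta f_\delta' .
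\end{equation*}
As $\delta\to0$, we have $\delta^{-1}(\tau_{\delta s}U-U)\to-sU'$ in $H^1_\loc$. Hence also
\begin{equation*}
\frac{U^\delta-U}\delta=\frac1{p_\delta}\int\varphi(s)\,\frac{\tau_{\delta s}U-U}\delta\,\tau_{\delta s}p\,ds\to-U'\int s\varphi(s)\,ds=0\quad\text{in }H^1_\loc .
\end{equation*}
Since $\int s\varphi'=-1$, the integral containing $m$ converges to $U'm$ in $H^{-1}_\loc$. Each term is bounded by a product of local norms with finite moments. So we may pass to the limit under the time integral, which proves~\eqref{eq:U}.

For $\tilde p=p_z$, the identity~\eqref{eq:U} reads $\partial_tU=(2q+4z)U'-8a$. This gives the equation for $\beta$. For $\tilde p=\bar p$, it reads $\partial_tU=4iU[2q\theta'+4\Im(za)]$. The function $\theta^\delta=-\frac12\Im\log p_\delta$ obeys $\partial_t\theta^\delta=\partial_tU^\delta/(4iU^\delta)$, and letting $\delta\to0$ gives the equation for $\theta$.
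\end{proof}

We now compute the determinant described in the introduction. Set
\begin{equation*}
\mu=\Re p,\qquad j_\mu=\Re j,\qquad\nu=\Im p_z,\qquad j_\nu=\Im j_z .
\end{equation*}

\begin{prop}[Quadratic identity]\label{prop:identity}
For each $z\in\C_+$ we have
\begin{equation}\label{eq:identity}
\mu j_\nu-\nu j_\mu=2y+\big(2\Im a+\theta\,\partial_t\beta\big)'-\partial_t(\theta\beta')+2y\,\partial_\lambda\Re(r_+\overline{r_-}).
\end{equation}
In particular, $\mu j_\nu-\nu j_\mu\sim2y\,\partial_\lambda\Re(r_+\overline{r_-})$.
\end{prop}

\begin{proof}
Write $p=p_1+ip_2$ and $a=a_1+ia_2$. From~\eqref{eq:j},
\begin{align*}
j_\mu&=-(2q+4\lambda)p_1+4yp_2,\\
j_\nu&=-(2q+4\lambda)\partial_\lambda p_2-4y\partial_\lambda p_1-4p_2 .
\end{align*}
The terms containing $q$ cancel in the determinant, and we are left with
\begin{equation}\label{eq:det1}
\mu j_\nu-\nu j_\mu=-2\Im(p^2)-2y\,\partial_\lambda|p|^2 .
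\end{equation}
Likewise, Lemma~\ref{lem:chain} says that
\begin{align*}
\partial_t\theta&=(2q+4\lambda)a_2+4ya_1,\\
\partial_t\beta&=(2q+4\lambda)\partial_\lambda a_1-4y\partial_\lambda a_2+4a_1 .
\end{align*}
As $\theta'=a_2$ and $\beta'=\partial_\lambda a_1$, the product rule gives
\begin{equation}\label{eq:det2}
(\theta\,\partial_t\beta)'-\partial_t(\theta\beta')=\theta'\partial_t\beta-\beta'\partial_t\theta=2\Im(a^2)-2y\,\partial_\lambda|a|^2 .
\end{equation}
The imaginary part of~\eqref{eq:riccati} is $\Im(p^2+a^2)=-y-\Im a'$, and $|a|^2-|p|^2=\Re(r_+\overline{r_-})$. Subtracting~\eqref{eq:det2} from~\eqref{eq:det1} therefore yields~\eqref{eq:identity}. The last claim follows because $\theta\beta'$ and $\theta\,\partial_t\beta$ belong to $\cA'$.
\end{proof}

The determinant is quadratic, but only its linear part survives averaging in time.

\begin{prop}\label{prop:linear}
For each $z\in\C_+$ we have
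\begin{equation}\label{eq:linear}
(\Re w)\,j_\nu-(\Im w')\,j_\mu+(\Im J')\,\mu-(\Re J)\,\nu\ \sim\ 2y\,\partial_\lambda\Re(r_+\overline{r_-}).
\end{equation}
\end{prop}

\begin{proof}
In this proof a tilde denotes subtraction of the mean. Up to a constant, the left side of~\eqref{eq:linear} is the difference between $\mu j_\nu-\nu j_\mu$ and
\begin{equation*}
D=\tilde\mu\tilde\jmath_\nu-\tilde\nu\tilde\jmath_\mu .
\end{equation*}
By Proposition~\ref{prop:identity}, it suffices to show that $D$ is negligible.

Let $\chi\in C_c^\infty(\R)$ be a probability density, and let $H$ be the compactly supported function with $H'=\delta_0-\chi$. Then $H*\tilde\nu\in H^2_\loc$, and~\eqref{eq:cons} and the product rule give
\begin{equation*}
\partial_t\big[\tilde\mu\,(H*\tilde\nu)\big]+\big[\tilde\jmath_\mu\,(H*\tilde\nu)\big]'
=-D+\tilde\mu\,(\chi*\tilde\jmath_\nu)-\tilde\jmath_\mu\,(\chi*\tilde\nu).
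\end{equation*}
The left side is negligible. On the right we substitute $j=j^\circ+p''$ from~\eqref{eq:j}. The second derivatives contribute $\tilde\mu\,(\chi*\tilde\nu)''-\tilde\mu''\,(\chi*\tilde\nu)$, which is an $x$-derivative. Thus
\begin{equation*}
D\sim\tilde\mu\,(\chi*\tilde\jmath^{\,\circ}_\nu)-\tilde\jmath^{\,\circ}_\mu\,(\chi*\tilde\nu),
\end{equation*}
where $j^\circ_\mu=\Re j^\circ$ and $j^\circ_\nu=\Im j^\circ_z$. By Lemma~\ref{lem:static}(iii), the right side tends to zero in $\cH$ as $\norm\chi_{L^\infty}\to0$. Hence $D$ is negligible.
\end{proof}

\section{Transport of the normal modes}\label{sec:modes}

Each seminorm in $\cA$ of a holomorphic tame family grows at most like a power of $1/y$. Such a family therefore has boundary values in the sense of distributions (cf.~\cite[\S3.1]{Hormander}). Precisely, if $\phi_y\to\phi$ in $C_c^\infty(\R)$ as $y\to0$, then $\int\phi_y(\lambda)A(\lambda+iy)\,d\lambda$ converges in $\cA$ to a limit that depends only on $\phi$, and does so continuously.

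For real $\phi\in C_c^\infty(\R)$, we define the \emph{normal mode} and its current by
\begin{align*}
\Phi(\phi)&=-\int\phi(\lambda)\big[\tfrac1\pi\Im p_z+4N\Re p\big](\lambda+i0)\,d\lambda\ \in\cA,\\
\Psi(\phi)&=-\int\phi(\lambda)\big[\tfrac1\pi\Im j_z+4N\Re j\big](\lambda+i0)\,d\lambda\ \in\cA' .
\end{align*}
Both have mean zero, by~\eqref{eq:axis} and the relation $\rho=4N\gamma$. Passing to the limit in~\eqref{eq:cons} gives
\begin{equation}\label{eq:modecons}
\partial_t\Phi(\phi)+\Psi(\phi)'=0 .
\end{equation}

\begin{prop}[Boltzmann--Gibbs principle]\label{prop:BG}
For every $\phi\in C_c^\infty(\R)$ we have $\Psi(\phi)\sim\Phi(v\phi)$.
\end{prop}

\begin{proof}
Multiply~\eqref{eq:linear} by $\phi/\gamma$ and integrate in $\lambda$. This preserves the relation $\sim$, because the Riemann sums converge in $\cH$. Now let $y\to0$. After an integration by parts, the right side tends to zero in $\cH$ by Lemma~\ref{lem:error}. By~\eqref{eq:axis} and $\rho=4N\gamma$, the left side converges in $\cH$ to
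\begin{equation*}
\int\phi\,\big[(j_\nu+4\pi Nj_\mu)-v(\nu+4\pi N\mu)\big](\lambda+i0)\,d\lambda
=-\pi\big[\Psi(\phi)-\Phi(v\phi)\big].
\end{equation*}
This limit is therefore negligible.
\end{proof}

For a function $F\in C_c^\infty(\R^2)$ of $(X,\lambda)$, we define
\begin{equation*}
Z_\eps(T,F)=\sqrt\eps\int\Phi\big(F(\eps x,\cdot)\big)(T/\eps,x)\,dx ,
\end{equation*}
and we define $Z^\Psi_\eps(T,F)$ in the same way with $\Psi$ in place of $\Phi$. If $F=f(X)\phi(\lambda)$, then $Z_\eps(T,F)=Y_\eps(\Phi(\phi);T,f)$. By~\eqref{eq:cov} and~\eqref{eq:j}, for $F$ supported in a fixed compact set there is $m$ so that
\begin{equation}\label{eq:Zbound}
\norm{Z_\eps(T,F)}_2+\norm{Z^\Psi_\eps(T,F)}_2\lesssim\norm F_{C^m}\quad\text{uniformly in }T\text{ and }\eps\leq1 .
\end{equation}
This allows us to replace $F$ by a finite sum of products when we take limits.

\begin{prop}[Transport]\label{prop:transport}
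Given $F\in C_c^\infty(\R^2)$, let $F_T(X,\lambda)=F(X+v(\lambda)T,\lambda)$. Then for each $T\in\R$,
\begin{equation*}
Z_\eps(T,F)-Z_\eps(0,F_T)\to0\quad\text{in }L^2(\Omega)\text{ as }\eps\to0 .
\end{equation*}
\end{prop}

\begin{proof}
We differentiate $Z_\eps(S,F_{T-S})$ in $S$ using~\eqref{eq:modecons}. With $G_S=\partial_XF_{T-S}$, this yields
\begin{equation*}
Z_\eps(T,F)-Z_\eps(0,F_T)=\int_0^T\big[Z_\eps^\Psi(S,G_S)-Z_\eps(S,vG_S)\big]\,dS .
\end{equation*}
By~\eqref{eq:Zbound}, we may replace $G_S$ by a step function of $S$ whose values are finite sums of products. For such a function the integral tends to zero by Proposition~\ref{prop:BG}.
\end{proof}

\section{Convergence of the fluctuation fields}\label{sec:conv}

It remains to compute the covariance of the normal modes and to express $q$ and $p$ in terms of them. Both tasks reduce to a boundary value problem in $\C_+$.

Given $B\in\cH$, we define the holomorphic function and the distribution
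\begin{equation*}
F_B(z)=\ip{p(z)}B,\qquad\langle M_B,\phi\rangle=\ip{\Phi(\phi)}B .
\end{equation*}
The function $u=\Re F_B$ is harmonic in $\C_+$, and $\partial_yu=-\Im F_B'$. So the definition of $\Phi$ says that
\begin{equation}\label{eq:robin}
\partial_yu=4\pi Nu+\pi M_B\quad\text{on }\R ,
\end{equation}
in the sense of distributional boundary values.

\begin{lem}\label{lem:robin}
If $M_B$ has compact support, then $\ip qB=-4\langle M_B,\gamma\rangle$. If $M_B=0$, then $F_B\equiv0$.
\end{lem}

\begin{proof}
Let $c=\ip qB$. By Lemma~\ref{lem:high},
\begin{equation}\label{eq:Fasymp}
|2\kappa F_B(z)-c|\lesssim|z|^{-3/8}(|z|/y)^C\quad\text{for }|z|\geq1 .
\end{equation}

First we check that $u$ is smooth up to the boundary away from the support of $M_B$. Let $u_0$ be its boundary value, and let $\zeta\in C_c^\infty(\R)$ equal $1$ on an open interval $I$ that misses this support. The difference between $u$ and the Poisson integral of $\zeta u_0$ vanishes on $I$, and so it extends harmonically across $I$. By~\eqref{eq:robin}, it follows that $|\partial_\lambda|(\zeta u_0)+4\pi Nu_0$ is smooth on $I$. As $|\partial_\lambda|$ is elliptic, $u_0$ is smooth on $I$.

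Extend $u$ to be even in $y$. Away from the support of $M_B$ we then have $\Delta u=8\pi Nu\,\delta(y)$. Since $N>0$, the function $|u|$ is subharmonic there. A nonnegative Lipschitz subharmonic function obeys the mean value inequality, up to a constant, in $L^s$ for every $s>0$ (see~\cite[Th.~4.1]{HL}). We apply this on discs of radius $|z|/2$, with $s$ so small that $|y|^{-Cs}$ is locally integrable. Together with~\eqref{eq:Fasymp}, this gives
\begin{equation}\label{eq:udecay}
|u(z)|\lesssim|z|^{-1/2}\quad\text{for all large }|z| .
\end{equation}
If $M_B=0$, then $|u|$ is subharmonic on $\C$ and vanishes at infinity, so $u\equiv0$. In this case $F_B$ is constant, and the constant is zero by~\eqref{eq:Fasymp}.

For the first claim, we extend $\gamma$ to $\C_+$ as the harmonic function $\Re w$. By~\eqref{eq:axis}, it satisfies $\partial_y\gamma=4\pi N\gamma$ on $\R$. Let $\chi=\chi(|z|)$ be a smooth cutoff equal to $1$ near the origin, and let $\chi_R=\chi(|z|/R)$. We apply Green's formula on $\{y>y_0\}$ and let $y_0\to0$. For $R$ large,~\eqref{eq:robin} gives
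\begin{equation*}
\iint_{\C_+}u\,\Delta(\gamma\chi_R)\,d\lambda\,dy=\pi\langle M_B,\gamma\rangle .
\end{equation*}
Now rescale by $R$ and let $R\to\infty$. By~\eqref{eq:Fasymp}, \eqref{eq:udecay}, and the last claim of Proposition~\ref{prop:mean}, dominated convergence applies. In polar coordinates $z=se^{i\vartheta}$ we have $\Re\kappa=s^{1/2}\sin\frac\vartheta2$ and $\Re\kappa^{-1}=s^{-1/2}\sin\frac\vartheta2$. So the left side converges to
\begin{equation*}
\iint_{\C_+}\Re\frac c{2\kappa}\,\Delta(\chi\Re\kappa)\,d\lambda\,dy
=\frac c2\int_0^\pi\sin^2\tfrac\vartheta2\,d\vartheta\int_0^\infty(s\chi''+2\chi')\,ds=-\frac{\pi c}4 . \qedhere
\end{equation*}
\end{proof}

\begin{prop}\label{prop:isometry}
For all $\phi,\psi\in C_c^\infty(\R)$ we have
\begin{equation*}
\ip{\Phi(\phi)}{\Phi(\psi)}=\int\phi\psi\rho\,d\lambda .
\end{equation*}
Thus $\Phi$ extends to an isometry from $L^2(\rho\,d\lambda)$ into $\cH$. Its range contains $\Re p(z)$ and $\Im p(z)$ for all $z\in\C_+$, and $q=\Phi(-4\gamma)$.
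\end{prop}

\begin{proof}
The form $\Gamma(\phi,\psi)=\ip{\Phi(\phi)}{\Phi(\psi)}$ defines a distribution $\Gamma(\lambda,\lambda')$ on $\R^2$. By Lemma~\ref{lem:static}(i) and~\eqref{eq:Zbound}, at any time $T$ we have
\begin{equation}\label{eq:Zcov}
\E\big[Z_\eps(T,F)Z_\eps(T,G)\big]\to\int\Gamma\big(F(X,\cdot),G(X,\cdot)\big)\,dX .
\end{equation}
By Proposition~\ref{prop:transport}, the right side is unchanged when $(F,G)$ is replaced by $(F_T,G_T)$. We take $F=f(X)\phi(\lambda)$ and $G=h(X)\psi(\lambda)$ with $\int f'h\neq0$, and differentiate at $T=0$. This gives $\Gamma(v\phi,\psi)=\Gamma(\phi,v\psi)$, that is,
\begin{equation*}
\big(v(\lambda)-v(\lambda')\big)\Gamma=0 .
\end{equation*}
As $v'\leq-4$, it follows that $(\lambda-\lambda')\Gamma=0$. Hence $\Gamma(\phi,\psi)=\langle\sigma,\phi\psi\rangle$ for some distribution $\sigma$ on $\R$.

To identify $\sigma$, we compute $\ip q{\Phi(\psi)}$ in two ways. For $B=\Phi(\psi)$, the distribution $M_B=\psi\sigma$ has compact support. So Lemma~\ref{lem:robin} gives
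\begin{equation*}
\ip q{\Phi(\psi)}=-4\langle\sigma,\gamma\psi\rangle .
\end{equation*}
On the other hand,~\eqref{eq:mean}, \eqref{eq:axis}, and $\rho=4N\gamma$ give
\begin{equation}\label{eq:qPhi}
\ip q{\Phi(\psi)}=\int\psi\,\big(-\rho'+4N\gamma'\big)\,d\lambda=-4\int\psi\gamma\rho\,d\lambda .
\end{equation}
As $\gamma>0$, we conclude that $\sigma=\rho$.

If $B\in\cH$ is orthogonal to the range of $\Phi$, then $M_B=0$. By Lemma~\ref{lem:robin}, $B$ is then orthogonal to $q$ and to the real and imaginary parts of every $p(z)$. So these all lie in the range, which is closed. Finally,~\eqref{eq:qPhi} identifies the preimage of $q$.
\end{proof}

Since $\norm q_\cH=1$, the proposition shows in particular that $\int16\gamma^2\rho\,d\lambda=1$.

For any $B\in\cH$, we now define $B^\dr\in L^2(\rho\,d\lambda)$ by requiring that $\Phi(B^\dr)$ be the orthogonal projection of $B$ onto the range of $\Phi$. Equivalently,
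\begin{equation}\label{eq:dr}
B^\dr\rho=M_B=-\big[\tfrac1\pi\Im F_B'+4N\Re F_B\big](\lambda+i0).
\end{equation}
For $A=\Re p(z)$, the number $\int A^\dr\psi\rho\,d\lambda$ is the value at $z$ of the harmonic function that vanishes at infinity and satisfies~\eqref{eq:robin} with source $\psi\rho$. This function is unique by the maximum principle. For $A=\Im p(z)$, it is the value of the harmonic conjugate that vanishes at $i\infty$.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:stream}]
At time zero, Lemma~\ref{lem:static}(i), \eqref{eq:Zbound}, and Proposition~\ref{prop:isometry} show that the variables $Z_\eps(0,F)$ converge jointly, in law and in covariance, to $\iint F\,d\mathcal W$.

Let $A$ be as in Theorem~\ref{thm:stream}, so that $A=\Phi(A^\dr)$ in $\cH$. Given $T$, $f$, and $\phi\in C_c^\infty(\R)$, set $F=f(X)\phi(\lambda)$. We apply Lemma~\ref{lem:static}(i) at time $T/\eps$, and then Proposition~\ref{prop:transport}, to obtain
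\begin{equation}\label{eq:approx}
\limsup_{\eps\to0}\norm{Y_\eps(A;T,f)-Z_\eps(0,F_T)}_2\leq\norm f_{L^2}\norm{A^\dr-\phi}_{L^2(\rho\,d\lambda)} .
\end{equation}
The right side also equals the $L^2$ distance between $\iint F_T\,d\mathcal W$ and the limit claimed in Theorem~\ref{thm:stream}. It can be made arbitrarily small, simultaneously for any finite collection of triples $(A,T,f)$. This proves Theorem~\ref{thm:stream}.

Taking $A=q$, we have $(A^\dr)^2\rho=16\gamma^2\rho$. The change of variables $\xi=v(\lambda)$ then gives Theorem~\ref{thm:main}.
\end{proof}

\section{Example: localized perturbations}\label{sec:local}

The approximation~\eqref{eq:approx} also determines the correlation of $q$ with any observable of the initial data, whether or not that observable is conserved. We apply this to a Cameron--Martin density.

\begin{proof}[Proof of Corollary~\ref{cor:local}]
The observable
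\begin{equation*}
B=\exp\Big(\int hq\,dx-\tfrac12\norm h_{L^2}^2\Big)
\end{equation*}
belongs to $\cA$. It is the density of the law of $q+h$ with respect to white noise. Consequently $\ip qB=\int h$, and
\begin{equation*}
F_B(z)=\int\big[\E\,p(x;z,q+h)-w(z)\big]\,dx
\end{equation*}
is the mean change in the conserved quantity $\int p\,dx$ that is caused by $h$. With $M_B$ given by~\eqref{eq:dr}, we define
\begin{equation}\label{eq:Ph}
P_h(v(\lambda))=-\frac{4\gamma(\lambda)M_B(\lambda)}{|v'(\lambda)|} .
\end{equation}
As $\gamma$ and $B^\dr$ lie in $L^2(\rho\,d\lambda)$, we have $P_h\in L^1(\R)$ and $\int P_h=\ip qB=\int h$.

By~\eqref{eq:approx} and Lemma~\ref{lem:static}(i), for $f,k\in C_c^\infty(\R)$ we have
\begin{equation}\label{eq:response}
\E\big[Y_\eps(q;1,f)\,Y_\eps(B;0,k)\big]\to\iint f(X+\xi)k(X)P_h(\xi)\,dX\,d\xi .
\end{equation}
Both sides are bounded by $C\norm f_{L^2}\norm k_{L^2}$, so this convergence extends to $k(X)=\frac12e^{-|X|}$. Take this $k$ and $f=\varphi-\varphi''$, so that $\int f(X+\xi)k(X)\,dX=\varphi(\xi)$. The right side of~\eqref{eq:response} is then $\int\varphi P_h$.

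Finally, let $t=1/\eps$. As $\mathcal S_t$ commutes with translations, we have
\begin{equation*}
\E\big[B(0,x')\,q(t,x)\big]=\E\,q^h(t,x-x')
\end{equation*}
as distributions in $x$. So the left side of~\eqref{eq:response} equals $\E\int\varphi(x/t)q^h(t,x)\,dx$.
\end{proof}

\section{Example: large circles}\label{sec:circle}

The KdV flow on $H^{-1}(\R/L\Z)$ is the continuous extension of the flow on smooth functions~\cite{KT,KV}, and it preserves white noise~\cite{QV,KMV}. Let $q^L$ be the solution with white noise initial data, regarded as a periodic distribution on $\R$.

\begin{cor}
Theorems~\ref{thm:main} and~\ref{thm:stream} hold for $q^L$, with the same limits, provided that $\eps\to0$ and $\eps L\to\infty$.
\end{cor}

\begin{proof}
The law~\eqref{eq:green} holds for smooth periodic solutions. It extends to $q^L$, because $q\mapsto p$ is continuous from $H^{-1}(\R/L\Z)$ to $H^1(\R/L\Z)$. The local bound~\eqref{eq:rbound} also holds for periodic white noise. Therefore the identities of Section~\ref{sec:identity} and the conservation law~\eqref{eq:modecons} are valid for $q^L$.

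At any one time, we may couple $q^L(t)$ with a white noise on the line so that the two agree on $[-L/2,L/2]$. The bound on $\psi_+$ over $[0,n]$ in Lemma~\ref{lem:weyl} does not involve the potential beyond $n+1$. So for $|x|\leq L/4$, the two versions of $r_\pm(x)$ differ by $O(y^{-2}e^{-cyL})$ in $L^k(\Omega)$.

Every observable used in Sections~\ref{sec:identity}--\ref{sec:conv} is built from $r_\pm$ by tame operations, $x$-derivatives, integration over bounded sets, and taking boundary values. The two versions of each therefore differ by $O(L^{-m})$, for every $m$, after pairing with a test function supported in $|x|\leq L/5$. The fields in our proof involve only $|x|\lesssim1/\eps=o(L)$. Hence Lemma~\ref{lem:static}(i) and~\eqref{eq:Zbound} hold for these observables of $q^L$, with the same form $\ip\cdot\cdot$, and centering with either mean gives the same limits. These are the only ways in which the law of the solution enters Sections~\ref{sec:identity}--\ref{sec:conv}, so the proof applies unchanged.
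\end{proof}

\begin{thebibliography}{99}

\bibitem{Aggarwal} A. Aggarwal, \emph{Effective velocities in the Toda lattice}, arXiv:2503.11407.

\bibitem{AN1} A. Aggarwal and M. Nicoletti, \emph{Fluctuations for the Toda lattice}, arXiv:2604.14346.

\bibitem{AN2} A. Aggarwal and M. Nicoletti, \emph{Hydrodynamic limit of the Toda lattice}, arXiv:2611.23805.

\bibitem{BCDF} B. Bertini, M. Collura, J. De Nardis, and M. Fagotti, \emph{Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents}, Phys. Rev. Lett. \textbf{117} (2016), 207201.

\bibitem{BW} C. Boldrighini and W. D. Wick, \emph{Fluctuations in a one-dimensional mechanical system. I. The Euler limit}, J. Stat. Phys. \textbf{52} (1988), 1069--1095.

\bibitem{BDE} T. Bonnemain, B. Doyon, and G. El, \emph{Generalized hydrodynamics of the KdV soliton gas}, J. Phys. A \textbf{55} (2022), 374004.

\bibitem{BR} T. Brox and H. Rost, \emph{Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities}, Ann. Probab. \textbf{12} (1984), 742--759.

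\bibitem{BdR} E. Bukieda and B. de Rijk, \emph{Nonlinear stability of periodic waves in the Korteweg--de Vries equation under localized perturbations}, arXiv:2607.08401.

\bibitem{Cardy} J. Cardy, \emph{$T\bar T$ deformation of correlation functions}, J. High Energy Phys. (2019), no.~12, 160.

\bibitem{CDY} O. A. Castro-Alvaredo, B. Doyon, and T. Yoshimura, \emph{Emergent hydrodynamics in integrable quantum systems out of equilibrium}, Phys. Rev. X \textbf{6} (2016), 041065.

\bibitem{CKV} A. Chapouto, R. Killip, and M. Vi\c{s}an, \emph{Bounded solutions of KdV: uniqueness and the loss of almost periodicity}, Duke Math. J. \textbf{173} (2024); arXiv:2209.07501.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

\bibitem{Doyon22} B. Doyon, \emph{Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems}, Comm. Math. Phys. \textbf{391} (2022), 293--356.

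\bibitem{Doyon26} B. Doyon, \emph{Where solitons are in a KdV soliton gas}, arXiv:2605.18093.

\bibitem{DS} B. Doyon and H. Spohn, \emph{Drude weight for the Lieb--Liniger Bose gas}, SciPost Phys. \textbf{3} (2017), 039.

\bibitem{El} G. A. El, \emph{The thermodynamic limit of the Whitham equations}, Phys. Lett. A \textbf{311} (2003), 374--383.

\bibitem{FL} H. L. Frisch and S. P. Lloyd, \emph{Electron levels in a one-dimensional random lattice}, Phys. Rev. \textbf{120} (1960), 1175--1189.

\bibitem{Halperin} B. I. Halperin, \emph{Green's functions for a particle in a one-dimensional random potential}, Phys. Rev. \textbf{139} (1965), A104--A117.

\bibitem{HL} Q. Han and F. Lin, \emph{Elliptic partial differential equations}, 2nd ed., Courant Lecture Notes 1, Amer. Math. Soc., 2011.

\bibitem{Hormander} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

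\bibitem{KT} T. Kappeler and P. Topalov, \emph{Global wellposedness of KdV in $H^{-1}(\mathbb T,\R)$}, Duke Math. J. \textbf{135} (2006), 327--360.

\bibitem{KMV} R. Killip, J. Murphy, and M. Vi\c{s}an, \emph{Invariance of white noise for KdV on the line}, Invent. Math. \textbf{222} (2020), 203--282.

\bibitem{KV} R. Killip and M. Vi\c{s}an, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. (2) \textbf{190} (2019), 249--305.

\bibitem{Kotani} S. Kotani, \emph{Construction of KdV flow: a unified approach}, Peking Math. J. \textbf{6} (2023); arXiv:2107.05428.

\bibitem{Laurens} T. Laurens, \emph{Global well-posedness for $H^{-1}(\R)$ perturbations of KdV with exotic spatial asymptotics}, Comm. Math. Phys. \textbf{397} (2023), 1387--1439.

\bibitem{MLT} A. Mikikits-Leitner and G. Teschl, \emph{Long-time asymptotics of perturbed finite-gap Korteweg--de Vries solutions}, J. Anal. Math. \textbf{116} (2012), 163--218.

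\bibitem{Mixing} \emph{Mixing of the white noise KdV flow on the line}, preprint, arXiv:2612.17147.

\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, \url{https://dlmf.nist.gov}.

\bibitem{QV} J. Quastel and B. Valk\'o, \emph{KdV preserves white noise}, Comm. Math. Phys. \textbf{277} (2008), 707--714.

\bibitem{Spohn82} H. Spohn, \emph{Hydrodynamical theory for equilibrium time correlation functions of hard rods}, Ann. Physics \textbf{141} (1982), 353--364.

\bibitem{Spohn} H. Spohn, \emph{Hydrodynamic scales of integrable many-particle systems}, arXiv:2301.08504.

\bibitem{Zam} A. B. Zamolodchikov, \emph{Expectation value of composite field $T\bar T$ in two-dimensional quantum field theory}, arXiv:hep-th/0401146.

\bibitem{Zhang} S. Zhang, \emph{Asymptotics of Titchmarsh--Weyl functions near the real axis and an application to the KdV hierarchy}, arXiv:2608.06034.

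\end{thebibliography}

\end{document}
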